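\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathsf d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\bB}{\mathbf B}

\title{\bf A conformally invariant renormalization fixed point for long-range percolation on the line}
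\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a continuum model of critical long-range percolation on $\R$ with kernel $|x-y|^{-1-\alpha}$ for every $1/3<\alpha<1$, which is the whole regime below the upper critical dimension in which the phase transition is continuous. The model is a non-trivial fixed point of the exact Euclidean renormalization group, and its construction uses no small parameter. We prove that every such fixed point is M\"obius covariant. In particular, if the critical model on $\Z$ has a scaling limit then this limit is conformally invariant. The main estimate holds in every dimension and also gives
\[
\P_{\beta_c}(|K|\geq n)\leq Cn^{-(d-\alpha)/(d+\alpha)}
\]
for long-range percolation on $\Z^d$ whenever $d/3<\alpha<d$.
\end{abstract}

\section{Introduction}

This paper concerns the continuum limit of critical long-range percolation below the upper critical dimension. On $\Z^d$, the model joins $x$ and $y$ with probability $1-e^{-\beta J(x-y)}$, where $J(x)$ is of order $\|x\|^{-d-\alpha}$. Much of its critical theory grew out of the hierarchical version of the model. There Hutchcroft \cite{Hhier} proved that the critical two-point function has order $\|x-y\|^{-d+\alpha}$, and deduced that mean-field behaviour fails for $\alpha>d/3$. He later computed the volume exponent $\delta=(d+\alpha)/(d-\alpha)$ in this regime and phrased the scaling limit problem in terms of a renormalization map built from the multiplicative coalescent \cite{Hvol}.

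A large part of this theory has since been transferred to $\Z^d$ \cite{Hsharp,BB,HII}. For $d/3<\alpha<1$, it is proven in \cite{HII} that $\delta$ takes its hierarchical value and that the $k$-point functions agree up to constants with M\"obius-covariant functions. Two basic predictions are beyond the reach of up-to-constants estimates: that this regime is governed by a renormalization fixed point, and that the fixed point is conformally invariant. See \cite{HII} and the open problems in \cite{HICM}. For Euclidean long-range field theories, the rigorous constructions of interacting fixed points that we know of are perturbations around the upper critical dimension \cite{BMS,Slade,GMR}. The conformal invariance of the long-range Ising model has been derived to all orders of the same expansion \cite{PRRZ}.

We prove that a fixed point exists, and that all fixed points are conformally invariant, for percolation in one dimension and every $1/3<\alpha<1$.

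\subsection{The model}

Put $\sigma=(d+\alpha)/2$. Unless we say otherwise, $d=1$, $1/3<\alpha<1$, and $J(x,y)=|x-y|^{-2\sigma}$.

A \textbf{configuration} is a finite or countable multiset $X$ of non-zero finite measures on $\R$, called \textbf{clusters}, such that
\[
S(X):=\sum_{\mu\in X}|\mu|^2<\infty,
\]
where $|\mu|$ is the total mass. Configurations form a Polish space under the metric $\dd(X,X')^2=\inf\sum_i\|\mu_i-\mu_i'\|_{\mathrm{BL}}^2$. Here the infimum is over enumerations padded with zeros, and $\|\cdot\|_{\mathrm{BL}}$ is the norm dual to the $1$-Lipschitz functions bounded by $1$.

Suppose that $X$ and $X'$ live on intervals with disjoint interiors. To \textbf{glue} them, join each $\mu\in X$ to each $\mu'\in X'$ independently with probability $1-\exp(-\iint J\,d\mu\,d\mu')$, and replace each connected component by the sum of its measures. We call the result $X*X'$. This operation is associative in law, and is the rule by which the lattice clusters of two adjacent intervals combine.

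A piecewise smooth homeomorphism $\varphi$ acts on measures by $\varphi[\mu]=\varphi_*(|\varphi'|^\sigma\mu)$, and hence on configurations and their laws. If $\varphi(x)=(c_1x+c_2)/(c_3x+c_4)$ is a M\"obius map then
\begin{equation}\label{eq:mob}
|\varphi'(x)\varphi'(y)|^\sigma J(\varphi(x),\varphi(y))=J(x,y),
\end{equation}
so that $\varphi$ commutes with gluing. We call the action of $x\mapsto\lambda x$ \textbf{dilation by $\lambda$}.

\begin{defn}\label{def}
A \textbf{continuum long-range percolation} assigns to each compact interval $I$ a law $\Pi_I$ on configurations supported in $I$, such that the following hold.
\begin{enumerate}
\item[(i)] If $I,I'$ are adjacent and $X\sim\Pi_I$, $X'\sim\Pi_{I'}$ are independent then $X*X'\sim\Pi_{I\cup I'}$.
\item[(ii)] $\varphi[\Pi_I]=\Pi_{\varphi(I)}$ for every increasing affine map $\varphi$.
\item[(iii)] $\sup_I\int(\sum_{\mu\in X}\mu([0,1])^2)^k\,d\Pi_I(X)<\infty$ for every $k\geq1$.
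\item[(iv)] A sample of $\Pi_{[0,1]}$ is non-empty with positive probability.
\end{enumerate}
\end{defn}

Conditions (i) and (ii) say that $\Pi$ is fixed by gluing and rescaling, for every scale factor at once. Condition (iii) is the moment bound satisfied by the critical lattice model. It forces clusters to be atomless, and so excludes scale-free models built from heavy-tailed point masses. The parameter $\beta$ has been absorbed into the normalization of the measures.

\subsection{Our results}

\begin{theorem}\label{thm:main}
For every $1/3<\alpha<1$ there exists a continuum long-range percolation $\Pi$ such that $\varphi[\Pi_I]=\Pi_{\varphi(I)}$ for every compact interval $I$ and every M\"obius map $\varphi$ with no pole in $I$.
\end{theorem}

We obtain $\Pi$ as a limit of ordinary Bernoulli long-range percolation on stationary random weighted point sets. Its conformal symmetry is a case of the following general fact.

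\begin{theorem}[Scale invariance implies conformal invariance]\label{thm:mobius}
Suppose that $\Pi$ satisfies (ii) and (iii), and satisfies (i) for almost every value of $|I|/|I'|$. Then $\varphi[\Pi_I]=\Pi_{\varphi(I)}$ for every increasing M\"obius map $\varphi$ with no pole in $I$, and (i) holds without exception.
\end{theorem}

\begin{corollary}\label{cor:lattice}
Let $1/3<\alpha<1$, and consider critical long-range percolation on $\Z$ with a positive symmetric kernel asymptotic to $|x|^{-1-\alpha}$. Let $X_n$ consist of the measures $\beta_c^{1/2}n^{-\sigma}\sum_{x\in C}\delta_{x/n}$, where $C$ ranges over the clusters of the model restricted to $\{1,\dots,n\}$. The sequence $X_n$ is tight. If it converges in law, then its limit is $\Pi_{[0,1]}$ for a continuum long-range percolation $\Pi$ that is covariant under all M\"obius maps.
\end{corollary}

The analogue of the $k$-point function is the measure $\tau_k=\lim_{I\uparrow\R}\int\sum_{\mu\in X}\mu^{\otimes k}\,d\Pi_I(X)$. For $k\geq2$ this limit is increasing by (i) and locally finite by (iii).

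\begin{corollary}\label{cor:npoint}
For every continuum long-range percolation there are constants $A_2,A_3\in(0,\infty)$ such that $\tau_2$ and $\tau_3$ have densities
\[
A_2|x-y|^{-1+\alpha}\qquad\text{and}\qquad A_3\bigl(|x-y|\,|y-z|\,|z-x|\bigr)^{-(1-\alpha)/2}.
\]
\end{corollary}

\begin{remark}
We do not prove that the fixed point is unique, or that the sequence in Corollary~\ref{cor:lattice} converges. Theorem~\ref{thm:main} is unconditional, whereas Corollary~\ref{cor:lattice} reduces conformal invariance of the lattice model to the existence of its limit.
\end{remark}

\noindent\textbf{The tail of the volume.} The main estimate behind Theorem~\ref{thm:main} has a consequence in all dimensions. Let $K$ be the cluster of the origin.

\begin{theorem}\label{thm:tail}
Let $d\geq1$ and $d/3<\alpha<d$, and let $J:\Z^d\setminus\{0\}\to(0,\infty)$ be symmetric with $c\|x\|^{-d-\alpha}\leq J(x)\leq c^{-1}\|x\|^{-d-\alpha}$ for some $c>0$. Then there is a constant $C$ such that
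\[
\P_{\beta_c}(|K|\geq n)\leq Cn^{-(d-\alpha)/(d+\alpha)}\qquad\text{for every }n\geq1.
\]
\end{theorem}

This exponent is predicted to be sharp for all $\alpha$ up to the crossover to short-range behaviour. The bound was proven in \cite{HII} under a correlation length condition, which is verified there for $\alpha<1$. Without that condition, \cite{Hsharp} gives the smaller exponent $(d-\alpha)/2d$.

\medskip
\noindent\textbf{About the proof.} We apply Schauder's theorem to a renormalization map on laws of stationary weighted point sets. The map cuts the line at Poisson points, resamples the pieces independently, and rescales. Compactness comes from an estimate valid for \emph{every} finite weighted point set (Proposition~\ref{prop:apriori}). Its first step is an averaged form of the maximum cluster argument of \cite{Hhier,Hsharp}, and its key step counts trifurcations in the manner of Burton and Keane \cite{BK}. The unstable direction of the map is handled by a version of Krasnosel'skii's cone expansion argument. For Theorem~\ref{thm:mobius} we approximate a M\"obius map by piecewise affine maps. Treating a conformal map as a local similarity is an old idea, used rigorously for Voronoi percolation by Benjamini and Schramm \cite{BS}. Here the error vanishes because clusters have dimension $\sigma>\alpha$.

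\section{Proof}

Constants $c,C$ may change from line to line, and depend only on $d$, $\alpha$, the auxiliary exponents chosen below, and any indicated parameters.

\subsection{Preliminaries}

An \textbf{environment} is a purely atomic measure $m$ with finitely many atoms in each bounded set. Between distinct atoms $x,y$ we place an independent Poisson number of edges with mean, or \emph{rate}, $m(x)m(y)J(x,y)$. For a component $C$ we write $\mu_C=m|_C$ and $|C|=m(C)$, and $C(x)$ is the component of $x$. The configuration formed by the components of the graph induced on a bounded set $I$ is denoted $X_I$. We write $\E_m$ for expectation over the edges with $m$ fixed.

Write $X\preceq X'$ if the clusters of $X$ can be assigned to clusters of $X'$ so that those assigned to each $\mu'$ sum to at most $\mu'$. Matching each $\mu'$ with the largest cluster assigned to it gives
\begin{equation}\label{eq:order}
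X\preceq X'\quad\Longrightarrow\quad\dd(X,X')^2\leq2\bigl(S(X')-S(X)\bigr).
\end{equation}
For $0<\theta<1$ put $D_\theta(X)=\sum_{\mu\in X}|\mu|(1\wedge|\mu|)^\theta$. A set of configurations with a common compact support on which $D_\theta$ is bounded is relatively compact, since the ordered masses then have uniformly small $\ell^2$ tails.

\begin{lemma}[Removing edges]\label{lem:remove}
Consider countably many vertices with masses, joined by independent Poisson numbers of edges, and suppose that $S<\infty$ almost surely. Independently remove some of the edges, so that the removed edges between $i$ and $j$ have rate $A_{ij}$, and let $S^-$ be the new value of $S$. Put $Z=\sum_{i,j}A_{ij}|C(i)||C(j)|$, computed before the removal. Then $\E[(S-S^-)\one(Z\leq\eps)]\leq\eps$ for every $\eps>0$.
\end{lemma}

\begin{proof}
Let a superscript $e$ refer to the graph with the single edge $e$ deleted. If two vertices become disconnected, then a simple path between them contains a removed edge. Hence $S-S^-\leq\sum_{e=(i,j)}|C^e(i)||C^e(j)|$, summed over oriented removed edges. Since $Z^e\leq Z$, we may replace $\one(Z\leq\eps)$ by $\one(Z^e\leq\eps)$ in each term. The Mecke formula then bounds the expectation by $\E[Z\one(Z\leq\eps)]$.
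\end{proof}

\begin{lemma}[Continuity]\label{lem:cont}
Glue finitely many configurations on a fixed compact interval using a bounded continuous kernel. The law of the result is continuous in the configurations and in the kernel, with the uniform norm on kernels.
\end{lemma}

\begin{proof}
Take a convergent sequence of inputs, with kernels bounded by $\kappa$. The value of $S$ after gluing is tight, by comparison with the multiplicative coalescent, which is Feller on $\ell^2$ \cite[Proposition 5]{Aldous}. Let $F$ consist of all but the $j$ largest clusters of each input, and write $x_i$ for their masses. Then $s=\sum_Fx_i^2\to0$ as $j\to\infty$, uniformly along the sequence. Conditioning on the graph without $i$ gives
\[
\E\Bigl[\sum_{i\in F}x_i|C(i)|\,;\,S\leq T\Bigr]\leq s(1+\kappa T).
\]
Apply Lemma~\ref{lem:remove} to the edges touching $F$, for which $Z\leq2\kappa S\sum_Fx_i|C(i)|$. By \eqref{eq:order}, discarding $F$ has a uniformly small effect in probability. The claim is clear for the finite graph that remains.
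\end{proof}

The next lemma is where we use that $d=1$ and $\alpha<1$.

\begin{lemma}[Small gaps are negligible]\label{lem:gap}
Fix a bounded interval $I$ and $T<\infty$, and use any kernel at most $TJ$. Let $m$ be a random environment. Let $F=\bigcup_z[z,z+\eps]$, where $z$ ranges over a point process of intensity at most $T$ that is independent of $m$ and the edges. Then $\dd(X_I,X_{I\setminus F})\to0$ in probability as $\eps\to0$, uniformly over any family of such models for which $S(X_I)$ is tight.
\end{lemma}

\begin{proof}
Let $G=\sum_{\mu\in X_I}|\mu|\mu$, which has total mass $S(X_I)$, and let $G^*(z)=\sup_rG([z-r,z+r])/r$. By the Hardy--Littlewood inequality, $\{G^*>u\}$ has measure at most $CS(X_I)/u$. So if $u$ is large then, with probability uniformly close to one, at most $u$ gaps meet $I$ and $G^*\leq u$ at all their endpoints. On this event $G(F)\leq u^2\eps$, and each gap satisfies
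\[
\int_{[z,z+\eps]}\int_{[z,z+\eps]^c}J\,dG\,dG\leq Cu^2\int_0^\eps\int_0^\infty(s+s')^{-1-\alpha}\,ds'\,ds\leq Cu^2\eps^{1-\alpha}.
\]
By Lemma~\ref{lem:remove}, removing the edges that leave the gaps changes $S$ by $o(1)$ in probability. Deleting the atoms in $F$ then changes $S$ by at most $G(F)$. Conclude by \eqref{eq:order}.
\end{proof}

The last two lemmas hold in every dimension and for every kernel.

\begin{lemma}[Mean-field bound]\label{lem:mf}
Write the kernel as $J'+J''$ with $J',J''\geq0$, and let $C'(x)$ be the component of $x$ using only the $J'$-edges. Given a function $h\geq0$, put $p(x)=\E_m[1-e^{-\mu_{C(x)}(h)}]$ and $h'(x)=\sum_yJ''(x,y)p(y)m(y)$. Then
\[
p(x)\leq\E_m\bigl[1-e^{-\mu_{C'(x)}(h+h')}\bigr].
\]
\end{lemma}

\begin{proof}
Mark each atom $y$ independently with probability $1-e^{-m(y)h(y)}$, so that $p(x)$ is the probability that $x$ is connected to a mark. Condition on $C'(x)=A$, and let $U$ be the set of atoms connected to a mark by a path avoiding $A$. The edges off $A$ are unconditioned, so each $y$ lies in $U$ with probability at most $p(y)$. For $x$ to be connected to a mark, $A$ must contain a mark or have a $J''$-edge to $U$. Compute the probability of this given $U$ and apply Jensen's inequality.
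\end{proof}

\begin{lemma}[Moments]\label{lem:moments}
Give the vertices of a finite Bernoulli percolation model weights $u\geq0$. If $\Lambda\geq1$ and $\E\sum_Cu(C)(1\wedge u(C))\leq\Lambda$, then $\E(\sum_Cu(C)^2)^k\leq C_k\Lambda^{2k}$ for every integer $k\geq 1$.
\end{lemma}

\begin{proof}
We use the universal tightness theorem \cite[Theorem 2.2]{Hpower}. It states that if $Y$ is the largest intersection of a cluster with a finite vertex set and $M=\min\{n:\P(Y\geq n)\leq1/e\}$, then $\P(Y\geq sM)\leq e^{-s/9}$ for $s\geq1$. It extends to weights by attaching $\lfloor Lu(x)\rfloor$ pendant vertices to each $x$ with almost surely open edges and letting $L\to\infty$. Since $\E\max_Cu(C)\leq2\Lambda$, we get $\P(\max_Cu(C)\geq s)\leq Ce^{-cs/\Lambda}$.

By the BK inequality, for $s\geq4\Lambda$ the expected number of clusters of weight at least $s$ is at most twice this probability. Clusters of smaller weight satisfy $u(C)\leq4\Lambda(1\wedge u(C))$. Hence $\E\sum_Cu(C)^j\leq C_j\Lambda^j$ for $j\geq2$. Finally, expand $(\sum_Cu(C)^2)^k$ according to which clusters coincide, and apply the BK inequality to the distinct clusters.
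\end{proof}

\subsection{Upper bounds on the mass in small clusters}

In this subsection $d\geq1$ and $d/3<\alpha<d$, and $J$ is any symmetric kernel with $J(x,y)\geq\|x-y\|_\infty^{-2\sigma}$. The restriction $\alpha>d/3$ is exactly what allows us to choose
\[
(d-\sigma)/\sigma<\theta<1/2 .
\]
Let $m$ be an environment on $[0,1)^d$ and let $Y=\E_m\max_C|C|$. Let $\cC_r$ be the set of components for the kernel $J_r=(J-r^{-2\sigma})_+$, coupled increasingly in $r$. Note that $J-J_r\leq r^{-2\sigma}$ everywhere, and that $J_{2r}-J_r=(1-2^{-2\sigma})r^{-2\sigma}$ for points at distance at most $r$.

\begin{prop}\label{prop:apriori}
There is a constant $C$, independent of $m$ and $J$, such that
\[
E_r:=\E_m\sum_{C\in\cC_r}|C|\bigl(1\wedge r^{-\sigma}|C|\bigr)^\theta\leq C(Y+r^{\sigma-d})
\]
for every dyadic $r\leq1$. Moreover, $\E_mD_\theta(X_{[0,1)^d})\leq C(1+Y)^2$.
\end{prop}

We prove this using two lemmas, the first of which deals with large clusters. Let $T_r(u)$ be the expected total mass of the clusters in $\cC_r$ of mass at least $ur^\sigma$.

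\begin{lemma}\label{lem:large}
$T_r(u)\leq C(Y+u^{-1}r^{\sigma-d})$ for every dyadic $r\leq1$ and $0<u\leq1$.
\end{lemma}

\begin{proof}
For each dyadic cube $Q$ of side $r$ let $y_Q=\max_{C\in\cC_{2r}}\mu_C(Q)$, and put $Y_r=\sum_Q\E_my_Q$. Consider the $2^d$ children of a cube of side $2r$. The cluster realizing $y_Q$ for one child fails to be joined in $\cC_{4r}$ to the cluster realizing the largest of these values with conditional probability at most $\exp(-cr^{-2\sigma}y_Q^2)$. Since $ye^{-cr^{-2\sigma}y^2}\leq Cr^\sigma$, we get $Y_r\leq Y_{2r}+Cr^{\sigma-d}$. As $Y_1\leq Y$ and $\sigma<d$, it follows that $Y_r\leq Y+Cr^{\sigma-d}$.

Let $\nu$ be the sum of the measures of the clusters counted by $T_r(u)$. There are at most $|\nu|/(ur^\sigma)$ of these clusters. Add the edges of $J_{2r}-J_r$ continuously over a unit time interval. At all times, edges merging two distinct clusters charged by $\nu$ arrive at rate at least $cr^{-2\sigma}\sum_Q\nu(Q)(\nu(Q)-y_Q)_+$. There are fewer such mergers than there were clusters, so that
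\[
\E_m\sum_Q\nu(Q)(\nu(Q)-y_Q)_+\leq C_1r^\sigma u^{-1}\E_m|\nu|.
\]
For every $s>0$ we have $\nu(Q)\leq2y_Q+s+2s^{-1}\nu(Q)(\nu(Q)-y_Q)_+$. Take $s=4C_1r^\sigma/u$ and sum over $Q$ to get $\E_m|\nu|\leq2Y_r+sr^{-d}+\frac12\E_m|\nu|$.
\end{proof}

\begin{lemma}[Counting trifurcations]\label{lem:trif}
Consider finitely many vertices with masses $x_i$, joined by independent Poisson edges with rates at most $\kappa x_ix_j$. For $h>0$ let $p_i=\E[(1-e^{-h|C(i)|})\one(|C(i)|\leq1)]$. Then
\[
\sum_ip_i^3\leq24\,\E\sum_{|C|\leq3}\Bigl(h|C|(1\wedge h|C|)+\kappa|C|^2\Bigr).
\]
\end{lemma}

\begin{proof}
Put a Poisson number of marks with mean $hx_i$ at each vertex $i$. A \emph{link} of $i$ is either a mark at $i$, or an edge from $i$ to a component of the graph without $i$ that is marked and has mass at most $1$.

Condition on all marks and edges not at $i$. The number $n_i$ of links is Poisson with some mean $f$, and the links are independent of the other edges at $i$. The conditional probability $q$ that $C(i)$ is marked and has mass at most $1$ is at most $\P(n_i\geq1,|C(i)|\leq1)\leq1\wedge f$. Two additional links add mass at most $2$, so for $k=1,2$
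\[
\P(n_i=k+2,\ |C(i)|\leq3)\geq\tfrac1{12}f^2\,\P(n_i=k,\ |C(i)|\leq1).
\]
Therefore $\P(n_i\geq3,|C(i)|\leq3)\geq(1\wedge f)^2q/24\geq q^3/24$. Since $\E q=p_i$, the unconditional probability of this event is at least $p_i^3/24$ by Jensen's inequality.

Now consider a cluster $C$ with $g\geq1$ marks and surplus $s$, meaning that it has $s$ more edges than a spanning tree. Represent each mark by a pendant vertex, and repeatedly delete all other vertices of degree one. A vertex with three links keeps degree at least three, because each link starts a path to a mark. The sum of $\deg-2$ over the remaining graph is $2s-2$. So $C$ has at most $(g-2)_++2s$ vertices with three or more links.

Given $C$, the mean of $(g-2)_+$ is at most $h|C|(1\wedge h|C|)$. The surplus is at most the number of edges whose endpoints are connected without them. By the Mecke formula, the total surplus of the clusters of mass at most $3$ has mean at most $\frac\kappa2\E\sum_{|C|\leq3}|C|^2$.
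\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
Let $n$ be a large power of $2$ and let $R=nr\leq1$. Apply Lemma~\ref{lem:trif} with the clusters of $\cC_r$ as vertices, the edges of $J_R-J_r$, masses measured in units of $R^\sigma$, and $\kappa=n^{2\sigma}$. For $0<\eps\leq1$ and $0\leq p\leq1$ we have
\[
xp\leq\eps p^3/h+\eps^{-1/2}x(1\wedge hx)^{1/2},
\]
as is seen by considering whether $p^2\geq hx/\eps$. Sum this over the vertices, and integrate against $h^{-1-\theta}dh$ over $h\geq1$. Since $\theta<1/2$, we have $\int_1^\infty(1\wedge hx)^{1/2}h^{-1-\theta}dh\leq C(1\wedge x)^\theta$. In the chosen units we obtain
\[
\E_m\sum_{|C|\leq1}|C|^{1+\theta}\leq C\eps\,\E_m\sum_{|C|\leq3}\bigl(|C|(1\wedge|C|)^\theta+n^{2\sigma}|C|^2\bigr)+C\eps^{-1/2}\E_m\sum_ix_i(1\wedge x_i)^\theta,
\]
where $C$ ranges over $\cC_R$. Split the sum of $|C|^2$ at mass $u$, and the last sum at $x_i=n^{-\sigma}$. Taking $\eps$ to be a small constant and returning to the original units gives
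\[
E_R\leq C_2\Bigl(n^{-\sigma\theta}E_r+T_r(1)+n^{2\sigma}u^{1-\theta}E_R+n^{2\sigma}T_R(u)\Bigr),
\]
with $C_2$ independent of $n$ and $u$. Choose $u=u(n)$ so small that the third term can be absorbed on the left. Lemma~\ref{lem:large} then yields
\[
E_R\leq2C_2n^{-\sigma\theta}E_{R/n}+C_n(Y+R^{\sigma-d}).
\]
Since $\sigma\theta>d-\sigma$, we can fix $n$ with $2C_2n^{d-\sigma-\sigma\theta}\leq1/2$. Iterating, and using that $E_r\leq|m|<\infty$, proves the first claim.

For the second, apply the first claim with $r=1$ and an exponent $\theta_1\in((d-\sigma)/\sigma,\theta)$. Let $M(h)=\E_m\sum_C|C|(1-e^{-h|C|})$ for the full kernel. Lemma~\ref{lem:mf} with $J'=J_1$ gives $M(h)\leq C(1+Y)(h+M(h))^{\theta_1}$ for $h\geq1$, so that $M(h)\leq C(1+Y)^2h^{\theta_1}$. Integrate against $h^{-1-\theta}dh$.
\end{proof}

\subsection{Gluing estimates}

We return to $d=1$ and $J(x,y)=|x-y|^{-2\sigma}$. Fix exponents with
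\[
\frac{1-\alpha}{1+\alpha}<\theta<\min\Bigl\{\frac12,1-\alpha\Bigr\},\qquad\alpha<a<1-\theta,\qquad b=2\sigma-a .
\]
Then $a<\sigma<b<1$. Let $0<\delta\leq1$ be a gap width, which will eventually tend to zero. \emph{Constants never depend on $\delta$ unless we say so.} For $x$ in a bounded open interval $I$ put
\[
v_I(x)=(\delta+\operatorname{dist}(x,\partial I))^{-a},\qquad w_I(x)=(\delta+\operatorname{dist}(x,\partial I))^{-b}.
\]
If $I$ and $I'$ are at distance at least $\delta$, then $J(x,y)\leq w_I(x)v_{I'}(y)$ on $I\times I'$. For an environment $m$, define the concave function $\psi_I$ and the number $N_I$ by
\begin{gather*}
\psi_I(H)=\E_m\sum_{\mu\in X_I}\mu(v_I)\bigl(1-e^{-H\mu(w_I)}\bigr),\\
N_I=\inf\bigl\{y>0:\psi_I(H)\leq yH^\theta\text{ for all }H\geq y^{1/(1-\theta)}\bigr\}.
\end{gather*}
We have $N_I\leq m|_I(v_I)^{1-\theta}$, and
\begin{equation}\label{eq:psi}
\psi_I(H)\leq N_IH^\theta+N_I^{1/(1-\theta)}\qquad\text{for all }H\geq0.
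\end{equation}
Taking $H=(1+|I|)^b$ here and applying Lemma~\ref{lem:moments} gives
\begin{equation}\label{eq:SN}
\E_mS(X_I)^k\leq C_k(1+|I|+N_I)^{6k}.
\end{equation}
Dilating $m$ and $I$ by $\lambda\leq1$ replaces $\psi_I(H)$ by at most $\lambda^{\sigma-a}\psi_I(\lambda^{a-\sigma}H)$. It therefore multiplies $N_I$ by at most $\lambda^\zeta$, where $\zeta=(\sigma-a)(1-\theta)>0$.

\begin{lemma}\label{lem:glue}
Suppose that $m$ is carried by intervals $I_1,\dots,I_k\subseteq I$ at mutual distance at least $\delta$. Then $N_I\leq N_{I_j}+3\sum_{i\neq j}N_{I_i}$ for every $j$.
\end{lemma}

\begin{proof}
By adding neighbouring intervals to $I_j$ one at a time, it suffices to treat $k=2$. We write subscripts $i$ for $I_i$, and may assume that $N_1\geq N_2$ and $N_1>0$. Let $H\geq N_1^{1/(1-\theta)}$. Define $p$ as in Lemma~\ref{lem:mf} with $h=Hw_i$ on $I_i$, and put $M_i=\int_{I_i}v_ip\,dm$. Taking $J''$ to be the kernel between the two intervals gives
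\[
M_1\leq\psi_1(H+M_2),\qquad M_2\leq\psi_2(H+M_1).
\]
Thus $u=\max_iM_i/H$ satisfies $u\leq(1+u)^\theta$, so that $u\leq2$ and
\begin{equation}\label{eq:Mi}
M_i\leq\psi_i(3H).
\end{equation}
It follows that $M_2\leq2N_2H^\theta\leq2HN_2/N_1$, and then that $M_1\leq N_1H^\theta(1+2N_2/N_1)^\theta\leq(N_1+N_2)H^\theta$. Since $v_I\leq v_i$ and $w_I\leq w_i$ on $I_i$, we get $\psi_I(H)\leq M_1+M_2\leq(N_1+3N_2)H^\theta$.
\end{proof}

Let $\cM$ be the convex set of translation- and reflection-invariant laws of environments on $\R$ for which the mass of unit intervals is bounded by some deterministic constant. The \textbf{block} of $P\in\cM$ is the restriction of a sample to $(0,\ell)$, where $\ell$ is an independent exponential variable of mean one. Omitting the subscript $(0,\ell)$, we let $\bB(P)$ be the law of $(\ell,X)$ and put
\[
\bar S(P)=\E S(X),\qquad W(P)=\E\max_{\mu\in X}|\mu|,\qquad V_q(P)=\E N^q .
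\]
All of these are affine in $P$, and $\bar S\geq W^2$. The weights are large near the ends of a block, but stationarity makes this harmless.

\begin{lemma}\label{lem:average}
For $P\in\cM$ we have $\E\sum_{\mu\in X}|\mu|\mu(w)\leq C\bar S(P)$ and $\E\psi(1)\leq C\,\E D_\theta(X)$. Moreover, the laws of $N$ are tight as $\delta$ and $P$ vary with $W(P)$ bounded.
\end{lemma}

\begin{proof}
Realize the block on $(U,U+\ell)$, with $U$ uniform on $(0,1)$. Its configuration satisfies $X\preceq X'$, where $X'=X_{(0,\ell+1)}$ does not depend on $U$. Let $\E_U$ average over $U$, and extend $v,w$ by zero. Since $b<1$ and $a/(1-\theta)<1$, every measure $\mu$ satisfies $\E_U\mu(w)\leq C|\mu|$ and $\|\mu(v)\|_{L^{1/(1-\theta)}(dU)}\leq C|\mu|$. Put $\Psi=\E_m\sum_{\mu\in X}\mu(v)(1\wedge\mu(w))^\theta$. By monotonicity under $\preceq$ and H\"older's inequality,
\[
\E_U\E_m\sum_{\mu\in X}|\mu|\mu(w)\leq C\,\E_mS(X'),\qquad\E_U\Psi\leq C\,\E_mD_\theta(X').
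\]
The first two claims follow, since $\psi(1)\leq\Psi$ and the density of $\ell+1$ is at most $e$ times that of $\ell$. For the last, note that $\psi(H)\leq\Psi H^\theta$ for $H\geq1$, so that $N\leq1\vee\Psi$. Proposition~\ref{prop:apriori} and a dilation bound $\E_mD_\theta(X')$ by a polynomial in $\ell$ and $\E_m\max_{X'}|\mu|$. The latter has mean at most $eW(P)$.
\end{proof}

\subsection{The renormalization map}

Let $0<t\leq1/2$ and $\lambda=1-t$. We define $R=R_{t,\delta}:\cM\to\cM$ as follows. Cut $\R$ at the points of a Poisson process of rate $t$. For each pair of consecutive cuts $z<z'$, fill $(z+\delta,z')$ with the restriction of an independent sample of $P$, and leave the rest of the line empty. Then dilate by $\lambda$. Reflection invariance is preserved, since centring the gaps on the cuts only translates the picture.

Before dilation, the block of $RP$ has exponential length of rate $\lambda$. The cuts split it into $k$ intervals with probability $\lambda t^{k-1}$, and their lengths $\ell_1,\dots,\ell_k$ are independent exponentials of mean one. Each interval after the first loses an initial segment of length $\delta$. The first loses a segment of independent length at most $\delta$, and this length is zero with probability at least $1-t\delta$. We call what remains of these intervals the \textbf{pieces}. They are independent and at mutual distance at least $\delta$. By stationarity and lack of memory, each piece that is not entirely lost is a translate of a block of $P$.

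This description has two consequences. First, by Lemma~\ref{lem:cont}, the law $\bB(RP)$ is a function of $\bB(P)$ that extends continuously to all laws of pairs $(\ell,X)$ with $X$ supported in $[0,\ell]$. We also call this function $R$. Second, by Lemma~\ref{lem:glue} and \eqref{eq:SN}, if $V_{12}(P)\leq L$ then $\E S^2\leq C_L$ for the blocks of both $P$ and $RP$, and
\begin{equation}\label{eq:small}
|\bar S(RP)-\bar S(P)|+|W(RP)-W(P)|\leq C_Lt .
\end{equation}

The main result of this subsection is the following.

\begin{prop}\label{prop:fixed}
There are constants $\eps>0$, $q_0$ and $(L_q)_{q\geq q_0}$ with the following property. For every large $n$ there exist $0<t\leq1/n$ and a law $\bB_n^*$ fixed by $R=R_{t,1/n}$ such that, for each $k$, some $P\in\cM$ satisfies
\[
\bB(R^jP)\text{ is within Prokhorov distance $1/n$ of }\bB_n^*,\qquad\bar S(R^jP)\geq\eps/2,\qquad V_q(R^jP)\leq L_q
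\]
for all $0\leq j\leq k$ and all integers $q_0\leq q\leq n$.
\end{prop}

The proof rests on three estimates: large systems grow, heavy tails contract, and small systems shrink.

\begin{lemma}\label{lem:three}
There are constants $A\geq2$ and $q_0\geq12$ such that the following hold for all small $\delta$ and all $P\in\cM$ with $W(P)\leq A+2$.
\begin{enumerate}
\item[(a)] If $W(P)\geq A$ and $t$ is small then $W(RP)>W(P)$.
\item[(b)] If $q\geq q_0$ and $t$ is small depending on $q$, then $V_q(RP)\leq(1-t)V_q(P)+C_qt$.
\item[(c)] For each $L$ there is $0<\eps\leq1/3$ such that $\bar S(RP)<\bar S(P)$ whenever $V_{q_0}(P)\leq L$, $\eps\leq\bar S(P)\leq2\eps$, and $t$ is small depending on $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that $k\geq2$, which has probability $t$, and let $x_1,x_2$ be the largest masses in the first two pieces. The corresponding clusters fail to be joined with probability at most $\exp(-x_1x_2(\ell_1+\ell_2)^{-2\sigma})$. So the largest mass after gluing has conditional mean at least $x_1+x_2-(\ell_1+\ell_2)^\sigma$. Writing $W=W(P)$, we get
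\[
W(RP)\geq\lambda^\sigma\bigl((1-t\delta)W+t(e^{-\delta}W-2)\bigr)=W+t\bigl((e^{-\delta}-\delta-\sigma)W-2\bigr)-O(t^2).
\]
Since $\sigma<1$, we may take $A=8/(1-\sigma)$.

(b) Write $V=V_q(P)$. By Lemma~\ref{lem:glue}, two glued pieces satisfy $N^q\leq2\max_iN_i^q+C_q\min_iN_i^q$. By independence, $\E\min_iN_i^q\leq y^q+V\,\P(N_2>y)$ for every $y$. Lemma~\ref{lem:average} lets us choose $y$ with $C_q\P(N_2>y)\leq1$, and then $\E N^q\leq5V+C_q$. For $k\geq3$ pieces we have $\E N^q\leq(3k)^qV$. Therefore
\[
V_q(RP)\leq\lambda^{\zeta q}\bigl(V+t(5V+C_q)+C_qt^2V\bigr),
\]
which implies the claim when $\zeta q\geq7$.

(c) Let $s=\bar S(P)\leq1$ and fix $\theta_1\in((1-\sigma)/\sigma,\theta)$. Proposition~\ref{prop:apriori} and \eqref{eq:SN} give $\E D_{\theta_1}(X)\leq C_L$. For $u\leq1$ we have $D_\theta\leq u^{\theta-\theta_1}D_{\theta_1}+S/u$. Taking $u=\sqrt s$, Lemma~\ref{lem:average} gives $\E\psi(1)\leq C_Ls^\gamma$ with $\gamma=(\theta-\theta_1)/2$.

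Glue two pieces with configurations $X_1,X_2$. Let $\Lambda=1+\ell_1+\ell_2+N_1+N_2$ and $y=s^{-\gamma/4}\geq1$. The glued clusters satisfy
\[
\sum_{|C|\leq y}|C|^2\leq S(X_1)+S(X_2)+\sum_{\mu\in X_1\cup X_2}|\mu|\sum_z\bigl(y\wedge|C^\mu(z)|\bigr).
\]
Here $z$ runs with multiplicity over the far endpoints of the edges from $\mu$ to the other piece, and $C^\mu(z)$ is the component of $z$ once the atoms of $\mu$ are deleted. Use the notation of the proof of Lemma~\ref{lem:glue} with $H=\Lambda^2$, so that $h\geq1$. Given the atoms of $\mu$, the mean of $y\wedge|C^\mu(z)|$ is at most $2yp(z)$. By \eqref{eq:Mi} and concavity, the last sum therefore has $\E_m$-expectation at most
\[
2y(Z_1M_2+Z_2M_1)\leq6y\Lambda^2\bigl(Z_1\psi_2(1)+Z_2\psi_1(1)\bigr),\qquad Z_i=\E_m\sum_{\mu\in X_i}|\mu|\mu(w_i).
\]
By independence and Lemma~\ref{lem:average}, its contribution on the event $\{\Lambda\leq y\}$ is at most $C_Ly^3s^{1+\gamma}$.

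It remains to count the event $\{\Lambda>y\}$ and the clusters of mass greater than $y$. For any $j$ they contribute at most $y^{-j}\E[\Lambda^jS+S^{1+j/2}]$ to $\E S$. Take $j=\lceil8/\gamma\rceil$. If $q_0$ is large in terms of $j$, this is at most $C_Ls^2$ by \eqref{eq:SN} and Lemma~\ref{lem:glue}. Altogether, two glued pieces have $\E S\leq2s+C_Ls^{1+\gamma/4}$, which is at most $(2+\alpha/2)s$ if $s\leq2\eps$ and $\eps$ is small. Since $2\sigma=1+\alpha$,
\[
\bar S(RP)\leq\lambda^{2\sigma}\bigl(\lambda s+t(2+\alpha/2)s+C_Lt^2\bigr)\leq s-\alpha ts/2+C_Lt^2 .
\]
This is less than $s$ if $s\geq\eps$ and $t$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fixed}]
Let $\delta=1/n$ and let $P^0$ be the law of the empty environment. We first find $P^+\in\cM$ with $W(P^+)\geq A+3$ and $V_q(P^+)\leq C_q$ for every $q$.

Choose $\rho$ with $2\rho^\sigma<1<2\rho^a$, and $j$ with $\rho^j\leq\delta$. Put mass $\Lambda2^{-j}$ at the centre of each interval in the $j$th stage of the symmetric Cantor construction of ratio $\rho$ in $[0,1]$. Repeat this periodically and shift it uniformly. As in the proof of Lemma~\ref{lem:three}(a), the largest cluster in one period has mean mass at least $\Lambda-\sum_i(2\rho^\sigma)^i$. So $W(P^+)\geq A+3$ for a large constant $\Lambda$. The Cantor set has dimension greater than $a$, so $m|_I(v_I)\leq C(1+|I|)$, which gives the bound on $V_q$.

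Choose $L_q$ larger than both this bound and the constant $C_q$ of Lemma~\ref{lem:three}(b). Take $\eps$ from Lemma~\ref{lem:three}(c) with $L=L_{q_0}$, and define
\[
\cK=\bigl\{P\in\cM:\ \bar S(P)\geq\eps,\ W(P)\leq A+1,\ V_q(P)\leq L_q\text{ for all integers }q_0\leq q\leq n\bigr\}.
\]
This set is convex, and contains a mixture of $P^0$ and $P^+$. By Proposition~\ref{prop:apriori}, the closure $\overline\cK$ of $\bB(\cK)$ in the weak topology is compact. By uniform integrability, $\bar S$, $W$, $\bar S\circ R$ and $W\circ R$ are continuous on it. Since $\bar S\geq\eps$ on $\overline\cK$, compactness gives $W\geq\omega$ on $\overline\cK$ for some $0<\omega\leq\eps$. This $\omega$ may depend on $n$, but not on $t$.

Let $\chi=\chi(P)\in[0,1]$ be a continuous function of $\bar S(P)$, equal to $0$ when $\bar S(P)\leq2\eps$ and to $1$ when $\bar S(P)\geq3\eps$. Define the affine functional $\Phi_P=(1-\chi(P))\bar S+\chi(P)W$. For $P\in\cK$ we have
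\begin{equation}\label{eq:sep}
\Phi_P(P)-\Phi_P(P^0)\geq\omega,\qquad\Phi_P(P^+)-\Phi_P(P)\geq2 .
\end{equation}
Put $\Delta=\Phi_P(RP)-\Phi_P(P)$ and $\kappa=4|\Delta|/\omega$, and define
\[
f(P)=\begin{cases}(1-\kappa)RP+\kappa P^0&\text{if }\Delta\geq0,\\(1-\kappa)RP+\kappa P^+&\text{if }\Delta<0.\end{cases}
\]
By \eqref{eq:small} we have $\kappa=O(t)$ with $n$ fixed. We claim that $f(\cK)\subseteq\cK$ if $t$ is small.

The bounds on $V_q$ are preserved by Lemma~\ref{lem:three}(b). Since $f$ changes $\bar S$ and $W$ by $O(t)$, the other two constraints need checking only when $\bar S(P)\leq2\eps$ or $W(P)\geq A$. In the first case $\chi=0$, and $\Delta<0$ by Lemma~\ref{lem:three}(c), so that
\[
\bar S(f(P))=\bar S(P)-|\Delta|+\kappa\bigl(\bar S(P^+)-\bar S(RP)\bigr)\geq\bar S(P).
\]
In the second case $\chi=1$, and $\Delta>0$ by Lemma~\ref{lem:three}(a), so that $W(f(P))=W(P)+\Delta-\kappa W(RP)\leq W(P)$. This proves the claim.

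The map $f$ thus induces a continuous self-map of $\overline\cK$, which has a fixed point $\bB_n^*$ by the Schauder--Tychonoff theorem. Applying the corresponding functional $\Phi$ to the fixed point equation and using \eqref{eq:sep} gives $(1-\kappa)|\Delta|\geq\kappa\omega=4|\Delta|$. Hence $\Delta=\kappa=0$ and $R\bB_n^*=\bB_n^*$.

Finally, take $P_i\in\cK$ with $\bB(P_i)\to\bB_n^*$. For each $j$ we have $\bB(R^jP_i)\to\bB_n^*$. Suppose that $R^jP_i$ obeys the bounds on $V_q$ for all large $i$. Then $\bar S(R^jP_i)$ and $W(R^jP_i)$ converge to their values at $\bB_n^*$ by uniform integrability. In particular $W(R^jP_i)\leq A+2$ for large $i$, so that $R^{j+1}P_i$ obeys the same bounds by Lemma~\ref{lem:three}(b). The proposition follows by induction.
\end{proof}

\subsection{Passing to the continuum}

\begin{prop}\label{prop:limit}
There is a family $\Pi$ that satisfies (iii) and (iv), is covariant under all affine maps, and satisfies (i) for almost every value of $|I|/|I'|$.
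\end{prop}

\begin{proof}
For each large $n$, take $t$, $\delta=1/n$ and $R$ from Proposition~\ref{prop:fixed}. Let $k_n=\lceil n/t\rceil$, let $P_n$ be the law given by that proposition for $k=2k_n$, and put $\tilde P_n=R^{k_n}P_n$. By Proposition~\ref{prop:apriori} we may pass to a subsequence along which $\bB(\tilde P_n)$ converges to a limit $\bB_\infty$. Then $\bB(R^{j_n}\tilde P_n)\to\bB_\infty$ for any $j_n\leq k_n$.

\medskip\noindent\emph{The structure of $R^kP$.} By induction, $R^kP$ can be sampled as follows. For $1\leq i\leq k$, take independent Poisson processes of \emph{level $i$ cuts} of rate $t\lambda^{-i}$. Fill the intervals between consecutive cuts with independent samples of $P$ dilated by $\lambda^k$. Then empty $[z,z+\delta\lambda^i]$ for every level $i$ cut $z$. (The induction uses that a gap which crosses a cut of lower level ends inside the gap of that cut.)

For $k=k_n$ the total rate of cuts is $\lambda^{-k_n}-1\geq e^n-1$. So a given interval of length $\delta$ contains a cut with probability tending to one. This has two consequences, each holding up to an error in total variation that tends to zero.
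\begin{enumerate}
\item[(A)] For each $z$, the restrictions of a sample of $\tilde P_n$ to $(-\infty,z)$ and $(z+2\delta,\infty)$ are independent.
\item[(B)] Suppose that $\lambda^{j_n}\to\rho>0$. On a bounded interval, the dilation of $R^{j_n}\tilde P_n$ by $\lambda^{-j_n}$ is a sample of $\tilde P_n$ in which gaps of length at most $\delta\lambda^{-j_n}$ have been emptied at the points of an independent Poisson process of rate at most one.
\end{enumerate}
For (B), note that the dilated model has levels $1-j_n\leq i\leq k_n$. The levels $i\leq0$ have total rate $1-\lambda^{j_n}$ and gaps of length at least $\delta$. With high probability each of these gaps already contains a cut of positive level. In that case the additional cuts do nothing but empty their gaps.

\medskip\noindent\emph{Intervals of fixed length.} Let $P_n'$ be any of the sequences $R^{j_n}\tilde P_n$ with $j_n\leq k_n$, and let $g_n(\ell)=\E S(X_{(0,\ell)})$ under $P_n'$. These functions are increasing. By uniform integrability, the measures $g_n(\ell)e^{-\ell}d\ell$ converge to $g(\ell)e^{-\ell}d\ell$, where $g(\ell)$ is the conditional mean of $S$ under $\bB_\infty$. So $g$ has an increasing version, and $g_n\to g$ at its continuity points. By \eqref{eq:order},
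\[
\E\,\dd(X_{(0,\ell)},X_{(0,\ell')})^2\leq2|g_n(\ell)-g_n(\ell')| .
\]
Let $\ell_n$ converge to a continuity point $\ell$. Then the law of $X_{(0,\ell_n)}$ is close, for small $\eta$ and large $n$, to the law of the block conditioned to have length in $[\ell,\ell+\eta]$. It therefore converges to a law $\Pi_{[0,\ell]}$ that depends only on $\bB_\infty$, and under which $S$ has mean $g(\ell)$.

\medskip\noindent\emph{Scale invariance.} Given $0<\rho<1$, choose $j_n\leq k_n$ with $\lambda^{j_n}\to\rho$. By (B) and Lemma~\ref{lem:gap}, the law $\Pi_{[0,\rho\ell]}$ is the dilation of $\Pi_{[0,\ell]}$ by $\rho$ whenever $\ell$ and $\rho\ell$ are continuity points. Hence $g(\ell)=c\ell^{2\sigma}$, and every $\ell$ is a continuity point. Moreover $c>0$, because $\bar S(\tilde P_n)\geq\eps/2$. Define $\Pi_I$ by translation. This gives (iv) and covariance under increasing affine maps, and reflection covariance is inherited from $\cM$.

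\medskip\noindent\emph{Gluing.} Write $*_\eta$ for gluing with the kernel $J\wedge\eta^{-2\sigma}$, and let $z$ be uniform on $(0,1)$. Under $\tilde P_n$, if $2\delta<\eta$ then we can couple the edges so that
\begin{equation}\label{eq:sandwich}
X_{(0,1)\setminus[z,z+\eta]}\ \preceq\ X_{(0,z)}*_\eta X_{(z+2\delta,1)}\ \preceq\ X_{(0,1)} .
\end{equation}
Fix $z$ and $\eta$ and let $n\to\infty$. By (A) and Lemma~\ref{lem:cont}, the middle term converges in law to $X*_\eta X'$, where $X\sim\Pi_{[0,z]}$ and $X'\sim\Pi_{[z,1]}$ are independent. In particular $\E S(X*_\eta X')\leq g(1)$. By monotone convergence and \eqref{eq:order}, it follows that $X*_\eta X'\to X*X'$ as $\eta\to0$. On the other hand, Lemma~\ref{lem:gap} shows that the values of $S$ for the outer terms of \eqref{eq:sandwich} are close in probability as $\eta\to0$, uniformly in $n$. Hence $X*X'\sim\Pi_{[0,1]}$ for almost every $z$.

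\medskip\noindent\emph{Moments.} Fix a bounded interval $I$, an integer $k$, and $q\geq\max\{q_0,4k\}$. For $n\geq q$ there is $\ell_n\in[1,2]$ with $\E N_{(0,\ell_n)}^q\leq e^2L_q$ under $\tilde P_n$. Divide the line into intervals $I_j$ of length $\ell_n$ separated by gaps of length $\delta$, with a uniform shift. Keep only the atoms in finitely many of the $I_j$, including all those that meet $I$.

Define $p$ as in Lemma~\ref{lem:mf} with $h=1$, and put $M_j=\int_{I_j}v_jp\,dm$. On $I_j\times I_i$ we have $J\leq C|i-j|^{-2\sigma}w_jv_i$, and $w_j,v_j\geq1/2$ on $I_j$. So Lemma~\ref{lem:mf} and \eqref{eq:psi} give, for any $\eta>0$,
\[
M_j\leq\psi_j\Bigl(2+C\sum_{i\neq j}|i-j|^{-2\sigma}M_i\Bigr)\leq\eta\sum_{i\neq j}|i-j|^{-2\sigma}M_i+C_\eta(1+N_j)^2 .
\]
The $M_j$ are bounded random variables and $2\sigma>1$. Taking $\eta$ small therefore gives $\max_j\|M_j\|_{q/2}\leq C_q$. Lemma~\ref{lem:moments}, with weights $m|_{[0,1]}$, now bounds the $k$th moment of $\sum_C\mu_C([0,1])^2$ independently of $I$ and $n$. By Lemma~\ref{lem:gap} and Fatou's lemma, the same bound holds under $\Pi_I$ with $(0,1)$ in place of $[0,1]$. Covering $[0,1]$ by three translates of $(0,1)$ gives (iii).
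\end{proof}

\subsection{M\"obius covariance}

\begin{proof}[Proof of Theorem~\ref{thm:mobius}]
Let $X\sim\Pi_I$ and $G=\sum_{\mu\in X}|\mu|\mu$. For an interval $B$, Cauchy--Schwarz gives $G(B)^2\leq S(X)\sum_\mu\mu(B)^2$. By (ii) and (iii), the last sum has $k$th moment at most $C_k|B|^{2\sigma k}$. Fix $\gamma\in(\alpha,\sigma)$. By Borel--Cantelli over dyadic intervals, $\sup_BG(B)/|B|^\gamma$ is almost surely finite. In particular, clusters are atomless and
\begin{equation}\label{eq:energy}
\iint|x-y|^{-\alpha}\,dG(x)\,dG(y)<\infty\qquad\text{almost surely.}
\end{equation}

Divide $I$ into intervals $I_j$ using the grid $(U+\Z)/n$, with $U$ uniform on $(0,1)$. Let $X_j\sim\Pi_{I_j}$ be independent given $U$. Gluing these from left to right uses (i) at length ratios that are non-constant rational functions of $U$. The same is true of the intervals $\varphi(I_j)$. So the exceptional ratios almost surely do not occur, and gluing the $X_j$ gives a configuration $X\sim\Pi_I$ that is independent of $U$.

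Let $\varphi_n$ be the map that is affine on each $I_j$ and agrees with $\varphi$ at the endpoints. By (ii) we have $\varphi_n[X_j]\sim\Pi_{\varphi(I_j)}$, so gluing these configurations gives some $X_n'\sim\Pi_{\varphi(I)}$. Since $\varphi_n'=(1+O(1/n))\varphi'$ uniformly on $I$, the identity \eqref{eq:mob} gives
\[
(\varphi_n'(x)\varphi_n'(y))^\sigma J(\varphi_n(x),\varphi_n(y))\geq(1-C/n)J(x,y),
\]
with $C$ depending on $\varphi$ and $I$. Let $X_n^-$ be obtained from $X$ by removing each edge between different $X_j$ independently with probability $C/n$. The last inequality provides a coupling in which
\begin{equation}\label{eq:dom}
\varphi_n[X_n^-]\preceq X_n' .
\end{equation}

The grid separates $x$ from $y$ with probability $1\wedge n|x-y|$. So the quantity $Z$ of Lemma~\ref{lem:remove} satisfies
\[
\E[Z\mid X]=C\iint|x-y|^{-\alpha}\Bigl(1\wedge\frac1{n|x-y|}\Bigr)dG(x)\,dG(y).
\]
This tends to zero by \eqref{eq:energy} and dominated convergence. Hence $\dd(X,X_n^-)\to0$ in probability, and $\varphi_n[X_n^-]$ converges in law to $\varphi[\Pi_I]$.

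By \eqref{eq:dom}, every continuous function that is increasing for $\preceq$ is stochastically smaller under $\varphi[\Pi_I]$ than under $\Pi_{\varphi(I)}$. Apply this to the function $S$. Then apply the same statement for $\varphi^{-1}$ to the function $S(\varphi[\,\cdot\,])$, which gives the reverse comparison. Thus $S$ has the same law under $\varphi[\Pi_I]$ and $\Pi_{\varphi(I)}$. The non-negative difference $S(X_n')-S(\varphi_n[X_n^-])$ must therefore tend to zero in probability, and \eqref{eq:order} gives $\varphi[\Pi_I]=\Pi_{\varphi(I)}$.

Finally, the increasing M\"obius maps that preserve an interval act transitively on its interior, and they commute with gluing. So (i) holds for every ratio of lengths.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:mobius} to the family from Proposition~\ref{prop:limit}. Every decreasing M\"obius map is an increasing one composed with a reflection.
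\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:npoint}]
Glue independent samples of $\Pi_{[-L,-1/L]}$ and $\Pi_{[1/L,L]}$, and let $\tau_k^L$ be the mean of $\sum_\mu\mu^{\otimes k}$ for the result. By Theorem~\ref{thm:mobius} and \eqref{eq:mob}, the law of this configuration is invariant under $x\mapsto-1/x$. By (i) we have $\tau_k^L\leq\tau_k$.

For fixed $T$ and $\eta$, the configuration dominates the $*_\eta$-gluing of samples on $[-T,-1/L]$ and $[1/L,T]$. Let $L\to\infty$, using (ii), Lemma~\ref{lem:cont} and Fatou's lemma. Then let $\eta\to0$ and $T\to\infty$. This shows that $\tau_k^L\to\tau_k$ vaguely. So $\tau_k$ is covariant under $x\mapsto-1/x$ as well as under increasing affine maps, and hence under $\mathrm{PSL}_2(\R)$.

The diagonals are null, since clusters are atomless. The group acts transitively on pairs of distinct points, and on triples of distinct points up to permutation. So a covariant Radon measure that is symmetric in its arguments is unique up to a constant when $k=2$ or $3$. The stated densities are covariant by \eqref{eq:mob}, and the constants are positive by (iv).
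\end{proof}

\subsection{Consequences for lattice models}

We use two facts from \cite{DT}: the mean $\E_\beta|K|$ is finite for $\beta<\beta_c$, and for every finite set $B\ni0$
\begin{equation}\label{eq:DT}
\sum_{x\in B}\sum_{y\notin B}\bigl(1-e^{-\beta_cJ(y-x)}\bigr)\P_{\beta_c}(0\leftrightarrow x\text{ in }B)\geq1 .
\end{equation}
Constants may now depend on the lattice kernel.

\begin{proof}[Proof of Corollary~\ref{cor:lattice}]
The rescaled model is percolation in the environment $\beta_c^{1/2}n^{-\sigma}\sum_x\delta_{x/n}$. Its kernel is comparable to $|x-y|^{-2\sigma}$, and converges to it uniformly after truncation at any fixed height. By \cite[Theorem 1.1]{Hsharp}, we have $\sum_{|x|\leq n}\P_{\beta_c}(0\leftrightarrow x)\leq Cn^\alpha$. Hence $\E\sum_C\mu_C([0,1])^2\leq C$ for the clusters in any interval, and Lemma~\ref{lem:moments} bounds all higher moments. Tightness follows from Proposition~\ref{prop:apriori}.

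Suppose that $X_n$ converges in law. Then the rescaled clusters of any interval $I$ converge to the corresponding affine image $\Pi_I$ of the limit. The family $\Pi$ is covariant under all affine maps and satisfies (iii). The argument using \eqref{eq:sandwich} gives (i) for almost every ratio, the two sides now being exactly independent.

For (iv) we follow \cite{BB} and sum \eqref{eq:DT} over $B=[-k,k]$ with $n\leq k\leq2n$. For each $x$, the inner sums over $y$ total at most $C\sum_{j\leq2n+1}j^{-\alpha}\leq Cn^{1-\alpha}$. Therefore $\sum_x\P_{\beta_c}(0\leftrightarrow x\text{ in }[-2n,2n])\geq cn^\alpha$. It follows that $\E S(X_n)\geq c$, and this bound passes to the limit by uniform integrability. Now apply Theorem~\ref{thm:mobius}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
We may assume that $\|\cdot\|=\|\cdot\|_\infty$. Fix $\beta_c/2\leq\beta<\beta_c$, an exponent $\theta$ as in Proposition~\ref{prop:apriori}, and a power of two $R\geq1$. Let $K_R$ be the cluster of the origin for the kernel $(J-cR^{-2\sigma})_+$.

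Rescale the box $[0,2^k)^d$ to the unit cube, giving each vertex mass $(c\beta)^{1/2}2^{-k\sigma}$. Then $Y^2\leq C2^{-k\alpha}\E_\beta|K|$, which tends to zero as $k\to\infty$. Apply Proposition~\ref{prop:apriori} with $r=R2^{-k}$, divide by $2^{k(d-\sigma)}$, and let $k\to\infty$. This gives
\[
\E_\beta\bigl(1\wedge R^{-\sigma}|K_R|\bigr)^\theta\leq CR^{\sigma-d},
\]
with $C$ independent of $\beta$ and $R$.

Let $M=\E_\beta[1-e^{-R^{-\sigma}|K|}]$. The omitted part of the kernel satisfies $\sum_xJ(x)\wedge cR^{-2\sigma}\leq CR^{-\alpha}$. Since $\sigma-\alpha=d-\sigma$, Lemma~\ref{lem:mf} gives
\[
M\leq\E_\beta\bigl[1\wedge(R^{-\sigma}+CR^{-\alpha}M)|K_R|\bigr]\leq CR^{\sigma-d}\bigl(1+R^{d-\sigma}M\bigr)^\theta .
\]
As $\theta<1$, it follows that $M\leq CR^{\sigma-d}$. Hence $\P_\beta(|K|\geq n)\leq Cn^{-(d-\sigma)/\sigma}$ for every $n\geq1$, and $(d-\sigma)/\sigma=(d-\alpha)/(d+\alpha)$. The left side is left-continuous in $\beta$, so the bound also holds at $\beta_c$.
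\end{proof}

\end{document}
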